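\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[top=2.5cm, bottom=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

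\title{\sffamily\bfseries Spins in multiquadratic fields and the $16$-rank of class groups of $\Q(\sqrt{dp})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d$ be a squarefree integer and let $p$ vary over the primes. The conjectures of Cohn and Lagarias predict that the $2^j$-ranks of the narrow class group of $\Q(\sqrt{dp})$ have a limiting distribution. This was known up to the $8$-rank, and for the $16$-rank in a few families. We determine the distribution of the $16$-rank for every $d$. The main ingredient is an unconditional joint equidistribution theorem for the spins of primes attached to the involutions of a number field. As an application we show that the bound of genus theory is sharp for the $16$-rank.
\end{abstract}

\section{Introduction}
Genus theory expresses the $2$-torsion of a class group in terms of ramification. Write $\Cl^+(m)$ for the narrow class group of $\Q(\sqrt{m})$ and put
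$$
\rk_{2^j} \Cl^+(m) := \dim_{\FF_2} 2^{j - 1}\Cl^+(m)/2^j\Cl^+(m).
$$
By a theorem of Gauss, the $2$-rank is one less than the number of ramified primes. Much of the recent progress beyond this formula comes from varying several primes at once. This is how Smith \cite{Smith} found the distribution of all higher ranks over all imaginary quadratic fields. It is also how Koymans and Pagano \cite{KP2} showed that their extension \cite{KP1} of genus theory to multiquadratic fields is sharp. Such arguments need discriminants with spare prime factors. Without these, the standard tool is the Chebotarev Density Theorem, which does not apply once a prime has to split in a field that depends on that same prime. A difficulty of this kind is described in the introduction of \cite{KP2}.

The classical test case is the family $\Q(\sqrt{dp})$, with $d$ fixed and $p$ a varying prime. In 1983 Cohn and Lagarias \cite{CL} conjectured that $\Cl^+(dp)/2^j\Cl^+(dp)$ is determined by the Frobenius of $p$ in a \emph{governing field} depending only on $d$ and $j$. In particular, they predicted that each isomorphism type occurs for a set of primes with a rational density.

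For $j \leq 3$ this was proved by Stevenhagen \cite{Ste}. If $k$ is a number field and $\Sigma$ is a finite set of primes, write $k(\Sigma)$ for the maximal multiquadratic extension of $k$ unramified at the finite places outside $\Sigma$. Let $\Sigma_0$ be the set of primes dividing $2d$, and let $\Omega_d$ be the compositum of the fields $k(\Sigma_0)$ as $k$ runs through the quadratic subfields of $\Q(\Sigma_0)$. We will recover Stevenhagen's result in the following form.

\begin{theorem}
\label{tEight}
Let $d$ be a squarefree integer. For primes $p \nmid 2d$, the $2$-rank, the $4$-rank and the $8$-rank of $\Cl^+(dp)$ depend only on the Frobenius class of $p$ in $\Gal(\Omega_d/\Q)$.
\end{theorem}

The $16$-rank behaves differently. Assuming a conjecture on short character sums, Koymans and Milovic \cite{KM3} showed that it has no governing field for $d = -1$. The prediction about densities has been attacked one family at a time: see Milovic \cite{Mil} and Koymans--Milovic \cite{KM1} for $d = -2$, Koymans \cite{Koy} for $d = -1$, and Piccolo \cite{Pic} for $d = -3$ with $p \equiv 1 \bmod 4$. In these families the $2$-part of the class group is cyclic, and the proofs start from an explicit criterion special to the family. The algebraic and analytic obstacles for general $d$ are discussed in \cite[Section 1.5]{Mil}.

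Our main theorem treats every $d$. Let $P(r, s, k)$ be the probability that a uniformly random $r \times s$ matrix over $\FF_2$ has rank $r - k$.

\begin{theorem}
\label{tMain}
Let $d$ be a squarefree integer. Put $u = 0$ if $d < 0$ and $u = 1$ if $d > 0$. Let $\mathcal{C}$ be a conjugacy class of $\Gal(\Omega_d/\Q)$, and let $r$ be the $8$-rank of $\Cl^+(dp)$ for the primes $p$ with Frobenius class $\mathcal{C}$. Then for $0 \leq k \leq r$ we have
$$
\lim_{x \to \infty} \frac{|\{p \leq x : \mathrm{Frob}(p) = \mathcal{C}, \ \rk_{16}\Cl^+(dp) = k\}|}{|\{p \leq x\}|} = \frac{|\mathcal{C}|}{[\Omega_d : \Q]} \cdot P(r, r + u, k).
$$
In particular, every isomorphism type of $\Cl^+(dp)/16\Cl^+(dp)$ occurs for a set of primes that has a natural density, and this density lies in $\Z[1/2]$.
\end{theorem}

Thus the passage from the $8$-rank to the $16$-rank follows the Cohen--Lenstra law in each of these thin families, with no genericity assumption on $d$. We give two consequences. The first extends to the $16$-rank the existence theorems of R\'edei \cite{Red} and Morton \cite{Mor}.

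\begin{corollary}
\label{cSharp}
Let $r_2 \geq r_4 \geq r_8 \geq r_{16} \geq 0$ be integers. There are infinitely many real and infinitely many imaginary quadratic fields whose narrow class groups have these $2$-, $4$-, $8$- and $16$-ranks.
\end{corollary}

In particular, Gauss' bound is attained by the $16$-rank for any number of ramified primes. Also, every finite abelian group of exponent dividing $8$ is the Sylow $2$-subgroup of the class group of infinitely many imaginary quadratic fields.

\begin{corollary}
\label{cPell}
Let $q$ be a prime with $q \not\equiv 3 \bmod 4$. Among the primes $p \equiv 1 \bmod 4$, those for which $x^2 - qpy^2 = -1$ is soluble in integers have lower density at least $21/32$ and upper density at most $22/32$.
\end{corollary}

The model of \cite{Ste2} predicts the density $2/3$. The case $q = 2$ was studied in \cite{KM2} under the conjecture on short character sums.

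We now turn to the analytic result behind Theorem \ref{tMain}. Let $K$ be a number field and let $\sigma$ be an automorphism of order $2$ with fixed field $E$. Fix a non-zero $\theta \in \OO_K$ with $\sigma\theta = -\theta$, and write
$$
\alpha = x_\sigma(\alpha) + y_\sigma(\alpha) \theta, \qquad x_\sigma(\alpha), y_\sigma(\alpha) \in E.
$$
Let $\Sigma$ be a finite set of primes containing those dividing $2 \Delta_K N(\theta)$, and put $\OO_\Sigma := \OO_K[1/\Sigma]$. The \emph{spin} of $\alpha \in \OO_\Sigma - E$ is the Jacobi symbol
$$
[\alpha]_\sigma := \leg{x_\sigma(\alpha)}{y_\sigma(\alpha)}_\Sigma, \qquad \text{where} \quad \leg{x}{y}_\Sigma := \prod_{\fq} \leg{x}{\fq}^{v_\fq(y)}
$$
and $\fq$ runs through the primes of $E$ outside $\Sigma$ that divide $y$. We put $[\alpha]_\sigma = 0$ for $\alpha \in E$. For $K = \Q(i)$ this is essentially the spin of Friedlander and Iwaniec \cite{FI}.

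\begin{theorem}
\label{tSpin}
Let $K$ be a number field of degree $n$, and let $\sigma_1, \dots, \sigma_r$ be distinct automorphisms of order $2$, with $r \geq 1$. Let $\Sigma$ be as above for each of them, and let $\fa$ be a fractional ideal supported on $\Sigma$. Let $W$ be a bounded, compactly supported function on $(K \otimes \R) \times \prod_{\ell \in \Sigma} (\fa \otimes \Z_\ell)$ that is continuous almost everywhere. Then, as $X \to \infty$,
$$
\sum_{\substack{\alpha \in \fa \\ \alpha\fa^{-1} \textup{ prime}}} W(\alpha/X, \alpha) \, [\alpha]_{\sigma_1} \cdots [\alpha]_{\sigma_r} = o\left(\frac{X^n}{\log X}\right).
$$
\end{theorem}

So in a multiquadratic field all the spins of a prime are jointly equidistributed. For automorphisms of order greater than $2$, spins were introduced in \cite{FIMR}, and their joint distribution was obtained conditionally in \cite{KM3}.

Let us explain how we avoid the conjecture on short character sums. As in \cite{FIMR}, a product of spins becomes a character sum on each line $\alpha + \Z v$, with a modulus that is a large power of the length. If the modulus is smooth, the $q$-analogue of van der Corput's method \cite{HB, GR} gives cancellation. We show that this happens for a positive proportion of the lines in a given direction, and that different directions behave independently. Almost every $\alpha$ then lies on about the same number of such lines, so the other lines are never needed. To connect spins to class groups, we compare residues in codimension $2$ and apply global reciprocity to a Brauer class. This replaces the explicit criteria used earlier.

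Unlike \cite{Mil, KM1, Koy, Pic}, our method gives no explicit error term. It also does not decide whether a governing field for the $16$-rank exists. We expect the densities to exist for the higher ranks too, but already the $32$-rank seems to require symbols that are cubic in $p$.

\section{Smooth numbers along linear forms}
\label{sSmooth}
All lattices come with a fixed basis, and $|\cdot|$ is the corresponding supremum norm. A \emph{cell} in a lattice $\Lambda$ is the intersection of a box with a residue class modulo $q\Lambda$; we call $q$ its modulus. Given a bounded box $\mathcal{B}$ with non-empty interior and a residue class, we write $\KK_X$ for the cell with box $X\mathcal{B}$, and call this a \emph{dilated cell}. Averages are denoted by $\EE$.

Let $E$ be a number field of degree $m$. For $y \in \OO_E$ put $f_X(y) = 1$ if $y \neq 0$ and $y$ has no prime ideal factor of norm greater than $X^{1/10}$, and put $f_X(y) = 0$ otherwise. Let $\rho_m > 0$ be the value of Dickman's function at $10m$. The goal of this section is the following result.

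\begin{proposition}
\label{pSmooth}
Let $\pi: \Lambda \to \OO_E$ be a homomorphism with image of finite index, let $\KK_X \subset \Lambda$ be a dilated cell, and let $u_1, \dots, u_k \in \Lambda - \ker \pi$. Then
$$
\EE_{\alpha \in \KK_X} (f_X(\pi(\alpha)) - \rho_m) g_1(\alpha) \cdots g_k(\alpha) = o(1),
$$
uniformly in functions $g_i: \Lambda \to [-1, 1]$ with $g_i(\alpha + u_i) = g_i(\alpha)$.
\end{proposition}

We repeatedly use the following consequence of Cauchy's inequality. Let $f$ be a real function on a product of $k$ finite sets. Let $g$ be a product of functions bounded by $1$, each of which is independent of at least one variable. Then
\begin{equation}
\label{eBox}
|\EE_h f(h) g(h)|^{2^k} \leq \EE_{h^0, h^1} \prod_{\omega \in \{0, 1\}^k} f(h_1^{\omega_1}, \dots, h_k^{\omega_k}).
\end{equation}
For a real function $f$ on a finite abelian group $Z$ and multisets $Q_1, \dots, Q_k$ in $Z$, the \emph{box norm} is defined by
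$$
\|f\|_{Q_1, \dots, Q_k}^{2^k} := \EE_{y \in Z} \, \EE_{h_i^0, h_i^1 \in Q_i} \prod_{\omega \in \{0, 1\}^k} f(y + h_1^{\omega_1} + \dots + h_k^{\omega_k}).
$$
If all $Q_i$ equal $Z$, this is the Gowers norm $\|f\|_{U^k}$. A \emph{progression} of rank $t$ is a multiset $Q = \{n_1e_1 + \dots + n_te_t : |n_i| \leq N_i\}$, and $\varepsilon Q$ is obtained by replacing each $N_i$ by $\varepsilon N_i$. We need two known results. The first is due to Sun \cite[Theorem 1.10]{Sun} and generalizes a theorem of Frantzikinakis and Host over $\Q$.

\begin{theorem}
\label{tSun}
Identify $\OO_E$ with $\Z^m$ by an integral basis $b_1, \dots, b_m$. Let $s \geq 2$ and $\varepsilon > 0$. There are positive integers $Q$ and $R$ such that the following holds for all large $N$ and all completely multiplicative $\chi: \OO_E \to \mathbb{C}$ with $|\chi| \leq 1$. Let $N'$ be the least prime greater than $10N$, and view the restriction of $\chi$ to $\{1, \dots, N\}^m$, extended by zero, as a function on $(\Z/N')^m$. This function can be written as $\chi_1 + \chi_2$, where $\|\chi_2\|_{U^s} \leq \varepsilon$ and $|\chi_1(y + Qb_i) - \chi_1(y)| \leq R/N$ for all $y$ and $i$.
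\end{theorem}

The second is the Bessel inequality of Tao and Ziegler \cite[Theorem 1.24]{TZ}.

\begin{theorem}
\label{tTZ}
Given $k, t \geq 1$ and $\eta > 0$, there is $\varepsilon > 0$ with the following property. Let $Z$ be a finite abelian group, let $f: Z \to [-1, 1]$, let $I$ be a finite set, and let $Q_{\gamma, i}$ be progressions of rank at most $t$ for $\gamma \in I$ and $1 \leq i \leq k$. If
$$
\EE_{\gamma, \gamma' \in I} \|f\|_{(\varepsilon Q_{\gamma, i} + \varepsilon Q_{\gamma', j})_{1 \leq i, j \leq k}} \leq \varepsilon,
$$
then $\EE_{\gamma \in I} \|f\|_{Q_{\gamma, 1}, \dots, Q_{\gamma, k}} \leq \eta$.
\end{theorem}

We combine these with K\'atai's method \cite{Kat}. Concatenation is used in a related way by Green and Sawhney \cite{GS}.

\begin{proof}[Proof of Proposition \ref{pSmooth}]
Put $f := f_X - \rho_m$.

\medskip \noindent \emph{Step 1: averages over cells.} Let $\KK \subset \OO_E$ be a cell of bounded modulus whose box has sides $\asymp X$ and lies in $|y| \ll X$. We claim that $\EE_{y \in \KK} f(y) = o(1)$, uniformly in $\KK$.

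For $y \neq 0$ we have $f_X(y) = \sum_{\fd \mid y} \mu(\fd)$, where $\fd$ runs through the products of prime ideals of norm greater than $X^{1/10}$. Only ideals with $N\fd \ll X^m$ occur, and they have a bounded number of prime factors. The lattice $\fd$ has a fundamental domain of diameter $O(N\fd^{1/m})$. Hence the proportion of non-zero $y \in \KK$ divisible by $\fd$ is $O(1/N\fd)$, and it is $(1 + o(1))/N\fd$ if $N\fd \leq X^m/\log X$. By the prime ideal theorem the remaining $\fd$ contribute $o(1)$, and the average of $f_X$ tends to
$$
1 + \sum_{j \geq 1} \frac{(-1)^j}{j!} \int_{\substack{t_1, \dots, t_j \geq 1 \\ t_1 + \dots + t_j \leq 10m}} \frac{dt_1 \cdots dt_j}{t_1 \cdots t_j} = \rho_m.
$$

\medskip \noindent \emph{Step 2: Gowers norms.} Fix $s \geq 2$ and let $N \asymp X$. We claim that the restriction of $f$ to $|y| \leq N$ has $U^s$-norm $o(1)$ on $(\Z/N')^m$. By changing the signs of the basis vectors, it suffices to treat the box $J = \{1, \dots, N\}^m$.

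Apply Theorem \ref{tSun} to $f_X$. Let $A$ be the operator that averages over the translations by $Qh$ with $h \in \Z^m$ and $|h| \leq \delta N$. It does not increase the $U^s$-norm, and it changes $\chi_1$ by $O(R\delta)$. Therefore
$$
\|f_X1_J - A(f_X1_J)\|_{U^s} \leq 2\varepsilon + O(R\delta).
$$
By Step 1 we have $A(f_X1_J) = \rho_m1_J + o(1)$ outside a set of density $O(Q\delta)$. The claim follows on letting $X \to \infty$, then $\delta \to 0$ and then $\varepsilon \to 0$.

\medskip \noindent \emph{Step 3: passing to a dual function.} We may assume that $k \geq 2$. After replacing the $u_i$ by multiples, we may also assume that they preserve the residue class of $\KK_X$. Put $e_i := \pi(u_i)$, and let $S$ be the average in the proposition.

Fix a small $\delta > 0$. Translating $\alpha$ by $\sum h_iu_i$ with $1 \leq h_i \leq \delta X$ changes $S$ by $O(\delta)$. We average over $h$ and apply (\ref{eBox}) for each $\alpha$. The right hand side of (\ref{eBox}) is non-negative, and each fiber of $\pi$ contains a proportion $O(X^{-m})$ of $\KK_X$. So if $\tilde{f}$ is the restriction of $f$ to a sufficiently large box $|y| \leq CX$, we get
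$$
|S| \ll \delta + \Big|X^{-m}\sum_y f(y)D(y)\Big|^{1/2^k},
$$
where
$$
D(y) := 1_{|y| \leq CX} \cdot \EE_{h, h'} \prod_{\omega \neq 0} \tilde{f}\Big(y + \sum_i \omega_i(h_i - h_i')e_i\Big).
$$
It remains to prove that $\sum_y f(y)D(y) = o(X^m)$ for fixed $\delta$.

For each principal prime ideal with norm in $(P, 2P]$ choose a generator $\gamma$ all of whose conjugates have size $\asymp P^{1/m}$. Let $\Gamma_P$ be the set of these generators, so that $|\Gamma_P| \asymp P/\log P$ for large $P$. Write $N\gamma$ for the absolute norm. Let $\Gamma$ be the union of $\Gamma_P$ over the powers of two $P$ in a fixed range $[P_0, P_1]$, and put $\mathcal{L} := \sum_{\gamma \in \Gamma} 1/N\gamma$. For large $X$ we have $f(\gamma y) = f(y)$, and the number of $\gamma \in \Gamma$ dividing $y$ has mean $\mathcal{L} + o(1)$ and variance $O(\mathcal{L})$ on the box $|y| \leq CX$. Hence
$$
\sum_y f(y)D(y) = \frac{1}{\mathcal{L}} \sum_{\gamma \in \Gamma} \sum_y f(y)D(\gamma y) + O(X^m\mathcal{L}^{-1/2}).
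$$
For any $P_0$ we can make $\mathcal{L}$ arbitrarily large. So it is enough to show that
\begin{equation}
\label{eKatai}
\lim_{P \to \infty} \limsup_{X \to \infty} \ \EE_{\gamma \in \Gamma_P} \Big|\frac{P}{X^m} \sum_y f(y)D(\gamma y)\Big| = 0.
\end{equation}

\medskip \noindent \emph{Step 4: concatenation.} Let $N$ be a large constant multiple of $XP^{-1/m}$, and let $f_P$ be the restriction of $f$ to $|y| \leq N$, viewed on $(\Z/N')^m$. For a small $\kappa > 0$ put
$$
Q_{\gamma, i} := \{t \cdot e_i N\gamma/\gamma : |t| \leq \kappa X/P\}.
$$
In the inner sum of (\ref{eKatai}) we translate $y$ by $\sum t_ie_iN\gamma/\gamma$ and $h_i$ by $-t_iN\gamma$, where $|t_i| \leq \kappa X/P$. Restoring the range of $h$ and the condition $|\gamma y| \leq CX$ costs $O(\kappa/\delta)$. After this substitution the factor of $D$ indexed by $\omega$ does not depend on $t_i$ if $\omega_i = 1$. Averaging over $t$ and applying (\ref{eBox}) gives
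\begin{equation}
\label{eDirectional}
\Big|\frac{P}{X^m} \sum_y f(y)D(\gamma y)\Big| \ll \|f_P\|_{Q_{\gamma, 1}, \dots, Q_{\gamma, k}} + \kappa/\delta,
\end{equation}
with an implied constant independent of $P$ and $\kappa$.

Let $\eta > 0$, and let $M \geq m$ be a power of two. Iterating Theorem \ref{tTZ}, we find $\varepsilon, \varepsilon' > 0$ depending only on $\eta$, $k$ and $M$ with the following property. To $(\gamma_1, \dots, \gamma_M) \in \Gamma_P^M$ attach the box norm of $f_P$ along the $s := k^M$ progressions
\begin{equation}
\label{eSums}
\varepsilon Q_{\gamma_1, i_1} + \dots + \varepsilon Q_{\gamma_M, i_M}, \qquad 1 \leq i_1, \dots, i_M \leq k.
\end{equation}
If these norms have average at most $\varepsilon'$, then the norms in (\ref{eDirectional}) have average at most $\eta$.

Linear dependence of $e_{i_1}/\gamma_1, \dots, e_{i_m}/\gamma_m$ over $\Q$ is a non-trivial polynomial condition on the $m^2$ coordinates of $\gamma_1, \dots, \gamma_m$. It therefore holds for $O(P^{m - 1/m}) = o(|\Gamma_P|^m)$ choices. For $P$ large we may thus discard a proportion $\varepsilon'/2$ of the tuples and assume that the steps of each progression (\ref{eSums}) span $E$. The probability measure on such a progression is bounded by a constant, depending on $P$, $\varepsilon$ and $\kappa$, times the uniform measure on $(\Z/N')^m$.

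In the definition of the box norm, the average over any one pair $h_i^0, h_i^1$ is a square. So we may replace the progressions one at a time by the whole group, at the cost of a constant factor. The box norm along (\ref{eSums}) is therefore $O_{P, \varepsilon, \kappa}(\|f_P\|_{U^s})$, which is $o(1)$ by Step 2. Since $\eta$ and $\kappa$ are arbitrary, this proves (\ref{eKatai}).
\end{proof}

\section{Proof of Theorem \ref{tSpin}}
In Subsection \ref{ssPrep} we collect the properties of spins that we need. In Subsection \ref{ssLines} we study the lines with smooth modulus, and in Subsection \ref{ssSieve} we sieve. We write $E_j$, $x_j$, $y_j$ for the objects attached to $\sigma_j$, and we put
$$
F(\alpha) := \prod_{j = 1}^r [\alpha]_{\sigma_j}, \qquad \langle \alpha, \beta \rangle := \prod_{j = 1}^r \leg{\sigma_j\alpha}{\beta}_\Sigma, \qquad T := \exp((\log X)^{1/3}).
$$
The Jacobi symbols in $\langle \alpha, \beta \rangle$ are taken in $K$. The letter $c$ denotes a positive constant that may change from line to line.

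\subsection{Preparations}
\label{ssPrep}
Reciprocity laws produce factors at $\Sigma$ and at infinity. The next definition covers all of them.

\begin{definition}
A function $\lambda: \Lambda \to \{0, \pm 1\}$ on a lattice is local if there are an integer $q \geq 1$ and finitely many non-zero homogeneous polynomials $P_i$, with coefficients in number fields $k_i$, with the following property. Where no $P_i$ vanishes, $\lambda(\alpha)$ depends only on $\alpha$ modulo $q$ and on the square classes of the $P_i(\alpha)$ at the places of $k_i$ dividing $q\infty$. On a product of two lattices we require the $P_i$ to be bihomogeneous.
\end{definition}

For example, if we enlarge $\Sigma$, then on $\fa$ the old function $F$ equals the new one times a local function.

\begin{proposition}
\label{pCut}
Let $\lambda$ be a local function on $\Lambda$. A dilated cell $\KK_X$ can be partitioned into $T^{O(1)}$ cells, whose moduli are $T^{O(1)}$ and have bounded prime factors, with the following property. Apart from cells containing a proportion $O(T^{-c})$ of the points, $\lambda$ is constant and no $P_i$ vanishes on each cell. The same holds on $\Lambda_1 \times \Lambda_2$ for products $\KK_Y \times \KK'_Z$ with $Y, Z \geq X^\varepsilon$, using products of cells.
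\end{proposition}

\begin{proof}
Divide each side of the box into $\lceil T \rceil$ equal parts, and split into residue classes modulo $q^t$, where $2^t \asymp T$. Rescale the box to have size $1$. If $P_i$ vanishes or changes its square class at a place $w$ on a cell, then $|P_i|_w \ll T^{-c}$ on that whole cell. For a non-zero polynomial on a bounded subset of $\R^N$ or on $\Z_\ell^N$, the set where $|P_i|_w \leq \delta$ has measure $O(\delta^c)$.
\end{proof}

Next we prove twisted multiplicativity. For $\Q(i)$ it is due to Friedlander and Iwaniec \cite{FI}, and the Hilbert symbol in the proof is Kubota's cocycle \cite{Kub}.

\begin{proposition}
\label{pTwist}
Let $\alpha, \beta \in \OO_\Sigma$, and suppose that none of $\alpha$, $\beta$, $\alpha\beta$ lies in any $E_j$. Then
$$
F(\alpha\beta) = F(\alpha)F(\beta)\langle \alpha, \beta \rangle \prod_{j = 1}^r \prod_w \big(y_j(\beta)y_j(\alpha\beta), \ y_j(\alpha)y_j(\alpha\beta)N_{K/E_j}(\beta)\big)_w,
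$$
where $w$ runs through the places of $E_j$ above $\Sigma \cup \{\infty\}$.
\end{proposition}

\begin{proof}
We may assume that $r = 1$. Write $\beta$, $\alpha$, $\alpha\beta$ as $x_i + y_i\theta$ for $i = 1, 2, 3$ respectively, and put $\nu := N_{K/E}(\beta)$. Then
\begin{equation}
\label{eY}
y_3 = x_1y_2 + x_2y_1, \qquad \nu y_2 = x_1y_3 - x_3y_1.
\end{equation}
Suppose that a prime of $E$ outside $\Sigma$ divides $\alpha\beta$. Then it divides $\alpha$, or it divides $\beta$, or $\sigma\alpha$ and $\beta$ have a common factor. In each case both sides vanish. So we assume that there is no such prime. By Hilbert reciprocity it is enough to prove, for each prime $\fq$ of $E$ outside $\Sigma$, that
\begin{equation}
\label{eLocal}
(y_1y_3, \ y_2y_3\nu)_\fq = \prod_{i = 1}^3 \leg{x_i}{\fq}^{v_\fq(y_i)} \cdot \prod_{\mathfrak{Q} \mid \fq} \leg{\sigma\alpha}{\mathfrak{Q}}^{v_\mathfrak{Q}(\beta)},
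\end{equation}
where factors with exponent zero are omitted. Note that $x_i$ is a unit at $\fq$ whenever $\fq \mid y_i$.

First suppose that $\fq \mid \nu$. Then $\fq$ splits and exactly one $\mathfrak{Q} \mid \fq$ divides $\beta$. The elements $y_1$ and $y_3$ are units, and $y_3/y_1 \equiv \sigma\alpha \bmod \mathfrak{Q}$. So the left hand side of (\ref{eLocal}) is the symbol of $\sigma\alpha$ modulo $\mathfrak{Q}$ raised to the power $v_\mathfrak{Q}(\beta) + v_\fq(y_2)$. Since $\sigma\alpha \equiv x_2$ if $\fq \mid y_2$, this proves (\ref{eLocal}).

Now suppose that $\fq \nmid \nu$. If $\fq$ divides no $y_i$, both sides are $1$. If $\fq$ divides exactly one $y_i$, the left hand side is the $v_\fq(y_i)$-th power of the symbol of $y_2y_3\nu$, $y_1y_3$ or $-y_1y_2\nu$, for $i = 1, 2, 3$ respectively. By (\ref{eY}) this element is congruent to $x_i$ times a square.

Finally, if $\fq$ divides two of the $y_i$, it divides all three. Then $\nu$ is a local square and $x_3 \equiv x_1x_2$. The first equation in (\ref{eY}) gives $(x_2y_1y_3, x_1y_2y_3)_\fq = 1$. Hence the left hand side of (\ref{eLocal}) equals $(x_1, y_1y_3)_\fq (x_2, y_2y_3)_\fq$, which is the right hand side.
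\end{proof}

We also need a simple form of the $q$-analogue of van der Corput's method \cite{HB, GR}.

\begin{proposition}
\label{pCorput}
Let $k \geq 2$, let $\ell$ be an odd prime and let $t_0 \in \Z$. Let $g_1, \dots, g_k: \Z \to [-1, 1]$ have periods $q_i \leq Q$ prime to $\ell$. Then for every interval $I$
$$
\sum_{t \in I} \leg{t + t_0}{\ell} g_1(t) \cdots g_k(t) \ll_k |I| \, \ell^{-1/2^{k + 1}} + \ell Q.
$$
\end{proposition}

\begin{proof}
Translate $t$ by $\sum q_ih_i$ with $1 \leq h_i \leq \ell$, at a cost of $O_k(\ell Q)$. For fixed $t$ the function $g_i$ does not depend on $h_i$. By (\ref{eBox}) the average over $h$ is at most the $U^k$-norm of the Legendre symbol on $\Z/\ell$. The $2^k$-th power of this norm is $O_k(\ell^{-1/2})$ by Weil's bound.
\end{proof}

\subsection{Good lines}
\label{ssLines}
Let $v \in \fa$ lie in none of the $E_j$. Fix a positive integer $q_v$ such that $q_vy_j(\alpha/v) \in \OO_{E_j}$ for all $\alpha \in \fa$ and all $j$. We put $w_v(\alpha) = 1$ if the following two conditions hold, and $w_v(\alpha) = 0$ otherwise:
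\begin{itemize}
\item $f_X(q_vy_j(\alpha/v)) = 1$ for every $j$;
\item some prime $\ell_0 > \exp(\sqrt{\log X})$ divides $\prod_j N_{E_j/\Q}(q_vy_j(\alpha/v))$ exactly once.
\end{itemize}
The function $w_v$ is constant on each line $\alpha + \Z v$. We call the line \emph{good} if $w_v = 1$ on it. Put $\rho := \rho_{n/2}^r$, and note that $\rho$ does not depend on $v$.

\begin{proposition}
\label{pGood}
Let $v, v' \in \fa$ be such that none of $v$, $v'$, $v/v'$ lies in any $E_j$. For every dilated cell $\KK_X \subset \fa$ we have
$$
\EE_{\alpha \in \KK_X} w_v(\alpha) = \rho + o(1), \qquad \EE_{\alpha \in \KK_X} w_v(\alpha)w_{v'}(\alpha) = \rho^2 + o(1).
$$
\end{proposition}

\begin{proof}
We first check that the second condition fails for a proportion $o(1)$ of the points. Up to a constant, the polynomial $\prod_j N_{E_j/\Q}(y_j)$ is the product of the linear forms $\iota - \iota\sigma_j$ over the unordered pairs $\{\iota, \iota\sigma_j\}$ of embeddings of $K$. These pairs are distinct, so the polynomial is squarefree. Hence for $\ell \leq X^{1/10}$ the product in the second condition is divisible by $\ell^2$ for a proportion $O(\ell^{-2})$ of the points. On the other hand, the second moment method shows that for almost all $\alpha$ the element $q_vy_1(\alpha/v)$ has a prime factor of degree $1$ with norm between $\exp(\sqrt{\log X})$ and $X^{1/10}$. This proves our assertion.

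It remains to treat the first condition. The $2r$ maps $\alpha \mapsto y_j(\alpha/v)$ and $\alpha \mapsto y_j(\alpha/v')$ have kernels $vE_j$ and $v'E_j$. These are distinct subspaces of the same dimension, so none contains another. We may therefore apply Proposition \ref{pSmooth} to any one of the factors $f_X$, with the other factors as the $g_i$. This replaces the factors one at a time by $\rho_{n/2}$.
\end{proof}

Put $\mathbf{N}(\alpha) := N_{K/\Q}(\alpha)/N\fa$, which is an integral form of degree $n$ on $\fa$.

\begin{proposition}
\label{pLinear}
Let $v \in \fa$ lie in none of the $E_j$, let $\KK_X \subset \fa$ be a dilated cell and let $\lambda$ be a local function. Let $\nu(\alpha) = \sum_{e \mid \mathbf{N}(\alpha)} c_e$, where $|c_e| \leq 1$ and $c_e$ is supported on squarefree $e \leq X^{1/10}$. Then
$$
\sum_{\alpha \in \KK_X} \nu(\alpha)w_v(\alpha)\lambda(\alpha)F(\alpha) \ll X^nT^{-c}.
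$$
\end{proposition}

\begin{proof}
Enlarge $\Sigma$ so that $v$ is a unit of $\OO_\Sigma$. By Proposition \ref{pTwist} with $\beta = v$, we may replace $F(\alpha)$ by $F(\alpha/v)$ after changing $\lambda$. Apply Proposition \ref{pCut}. Expanding the square gives $\sum_{\alpha \in \KK_X} \nu(\alpha)^2 \ll X^n(\log X)^{O(1)}$, so the exceptional cells are acceptable by Cauchy's inequality.

There are $T^{O(1)}$ other cells and $O(X^{n - 1})$ lines meeting $\KK_X$. It is therefore enough to prove the bound $O(X\exp(-c\sqrt{\log X}))$ for the sum of $\nu(\alpha)F(\alpha/v)$ over the intersection of one cell with one good line. This intersection consists of the points $\alpha + tv$ with $t$ in an arithmetic progression, and
$$
F(\alpha/v + t) = \prod_{j = 1}^r \leg{x_j(\alpha/v) + t}{y_j(\alpha/v)}_\Sigma.
$$
Group the prime ideals in the denominators according to the rational prime $\ell$ below them. This writes the right hand side as a product of functions of $t$ of period $\ell$, where the primes $\ell$ are at most $X^{1/10}$ and have product $X^{O(1)}$. The factor at $\ell_0$ is a Legendre symbol $\leg{t + t_0}{\ell_0}$. The other factors can be collected into $O(1)$ functions whose periods are at most $X^{1/5}$ and prime to $\ell_0$.

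The condition $e \mid \mathbf{N}(\alpha + tv)$ restricts $t$ to $O(n^{\omega(e)})$ classes modulo $e$, because the leading coefficient $\mathbf{N}(v)$ is fixed. If $\ell_0 \nmid e$, each class contributes $O(\ell_0^{-c}X/e + X^{3/10})$ by Proposition \ref{pCorput}. If $\ell_0 \mid e$, we use the trivial bound $O(X/e)$. Summing over $e$ gives $O(X(\log X)^n\ell_0^{-c})$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{tSpin}}
\label{ssSieve}
Call $\alpha \in \fa$ prime if $\alpha\fa^{-1}$ is a prime ideal. Consider a dilated cell with box $\mathcal{B}$ and modulus $q$ supported on $\Sigma$. By the upper bound sieve it contains $O(\mathrm{vol}(\mathcal{B})q^{-n}X^n/\log X)$ primes for large $X$, with a constant independent of $\mathcal{B}$ and $q$. Since $W$ is Riemann integrable, it suffices to prove that the sum of $F$ over the primes in a dilated cell $\KK_X$ is $o(X^n/\log X)$.

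Let $s$ be a large integer and put $R := s^4$. Choose $v_1, \dots, v_R \in \fa$ such that no $v_i$, and no $v_i/v_{i'}$ with $i \neq i'$, lies in any $E_j$. Enlarge $\Sigma$ so that $\OO_\Sigma$ is a principal ideal domain. This replaces $F$ by $\lambda F$ with $\lambda$ local. Call $\alpha$ \emph{rough} if $\mathbf{N}(\alpha)$ has no prime factor $\ell \leq X^{1/s}$. The primes that are not rough and the generators of $\fa$ are negligible in number. So the theorem follows, on letting $s \to \infty$, from the two estimates
\begin{align}
\sum_{\alpha \in \KK_X \text{ rough, composite}} \lambda(\alpha)F(\alpha) &= o\left(\frac{X^n}{\log X}\right), \label{eComposite} \\
\limsup_{X \to \infty} \frac{\log X}{X^n} \Big|\sum_{\alpha \in \KK_X \text{ rough}} \lambda(\alpha)F(\alpha)\Big| &\ll \frac{1}{s}. \label{eRough}
\end{align}

\begin{proof}[Proof of (\ref{eComposite})]
This is a bilinear estimate of the kind used in \cite{FI, FIMR}. The rough $\alpha$ for which $\alpha\fa^{-1}$ is not squarefree number $O(X^{n - 1/s})$. Up to this error, the sum in (\ref{eComposite}) is the sum over all factorizations $\alpha\fa^{-1} = \fp\mathfrak{m}$, with $\fp$ prime and $\mathfrak{m} \neq (1)$, weighted by $1/(1 + \omega(\mathfrak{m}))$.

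For each ideal class of $\fp$ fix an ideal $\fc$ supported on $\Sigma$ with $\fp\fc$ principal. Choose a generator $\mu$ of $\fp\fc$ whose conjugates have comparable size, and write $\alpha = \mu\beta$ with $\beta \in \fa\fc^{-1}$. We obtain $O(\log X)$ sums over ranges $|\mu| \ll Y$ and $|\beta| \ll Z$, where $YZ = X$ and $Y, Z \gg X^{1/(sn)}$. Apply Propositions \ref{pTwist} and \ref{pCut}. The proof of the latter also shows that the condition $\mu\beta \in \KK_X$ is constant on all but a proportion $O(T^{-c})$ of the products of cells. Up to an error $O(X^nT^{-c})$, we are left with $T^{O(1)}$ sums
$$
S = \sum_{|\mu| \ll Y} \sum_{0 < |\beta| \ll Z} a_\mu b_\beta \langle \mu, \beta \rangle, \qquad |a_\mu|, |b_\beta| \leq 1,
$$
where $a_0 = 0$. Put $k := 10sn^2$, so that $Y^k \gg X^{10n}$. The symbol is completely multiplicative in both entries, and a non-zero $\xi$ has $X^{o(1)}$ representations as a product of $k$ of the $\mu$. H\"older's inequality in $\beta$, followed by Cauchy's inequality in $\xi$, gives
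$$
|S|^{2k} \ll X^{o(1)} Z^{2n(k - 1)} Y^{kn} \sum_{\beta, \beta'} \Big|\sum_{\xi \in \fc^k, \ |\xi| \ll Y^k} \langle \xi, \beta\beta' \rangle\Big|.
$$
Suppose that a prime $\ell \notin \Sigma$ divides $N(\beta\beta')$ exactly once, and let $\fq$ be the corresponding prime factor of $\beta\beta'$. It is unramified of degree $1$, so the primes $\sigma_j\fq$ are distinct. Hence $\xi \mapsto \langle \xi, \beta\beta' \rangle$ is a non-trivial character with period $O(Z^{2n})$, and the inner sum is $O(Y^{kn}Z^{-n})$. For the remaining pairs $N(\beta\beta')$ is squarefull outside $\Sigma$, and there are at most $Z^nX^{o(1)}$ of them. Therefore $S \ll X^{n + o(1)}Z^{-n/(2k)}$, which saves a power of $X$.
\end{proof}

\begin{proof}[Proof of (\ref{eRough})]
In this proof the implied constants do not depend on $s$ or on the $v_i$. Let $g(\ell) \leq n/\ell$ be the proportion of $\alpha \in \fa$ with $\ell \mid \mathbf{N}(\alpha)$. By Mertens' theorem for $K$ we have
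$$
\prod_{\ell \leq X^{1/s}} (1 - g(\ell)) \ll \frac{s}{\log X}.
$$
Put $w := (R\rho)^{-1}\sum_i w_{v_i}$, so that $0 \leq w \leq 1/\rho$. We first show that $w$ is close to $1$ at most rough points.

Let $B \geq e^s$ be a constant that is large in terms of the $v_i$, and let $Q$ be the product of the primes up to $B$. Put $V := \prod_{B < \ell \leq X^{1/s}} (1 - g(\ell))$ and $U := V^{-1}1_{\text{rough}} - 1$. Below, $\EE_\alpha$ is the average over the $\alpha \in \fa \cap X\mathcal{B}$ with $\mathbf{N}(\alpha)$ prime to $Q$.

Let $v \neq v'$ be two of the $v_i$, and let $G, G'$ be functions bounded by $1$ that are invariant under $v$ and $v'$ respectively. Translating $\alpha$ by $Q(hv + h'v')$ with $1 \leq h, h' \leq X/(\log X)^2$ changes $\EE_\alpha UGG'$ by $o(1)$. So (\ref{eBox}) gives
\begin{equation}
\label{eFour}
|\EE_\alpha U(\alpha)G(\alpha)G'(\alpha) + o(1)|^4 \leq \EE_\alpha \EE_{h_0, h_1, h_0', h_1'} \prod_{i, j \in \{0, 1\}} U(\alpha + Q(h_iv + h_j'v')).
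\end{equation}
For $\ell > B$ the four polynomials $\mathbf{N}(\alpha + Q(h_iv + h_j'v'))$, in $n + 4$ variables, factor over $\overline{\FF}_\ell$ into pairwise non-proportional linear forms. Hence any $t$ of them are simultaneously prime to $\ell$ with probability $(1 - g(\ell))^t(1 + O(\ell^{-2}))$. We expand the product in (\ref{eFour}) and apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} with level $X^{1/10}$. Up to its sign, each of the $16$ terms is $1 + O(e^{-s/10})$ for large $X$, and the main terms cancel. Thus $\EE_\alpha UGG' \ll e^{-s/40}$.

We take $G = w_v$, and $G' = 1$ or $G' = w_{v'}$. Applying Proposition \ref{pGood} to each class modulo $Q$, we get for large $X$
$$
\EE_\alpha V^{-1}1_{\text{rough}} w_v = \rho + O(e^{-s/40}), \qquad \EE_\alpha V^{-1}1_{\text{rough}} w_vw_{v'} = \rho^2 + O(e^{-s/40}).
$$
Similarly $\EE_\alpha V^{-1}1_{\text{rough}} = 1 + O(e^{-s/40})$. It follows that $\EE_\alpha V^{-1}1_{\text{rough}}(w - 1)^2 \ll 1/R + e^{-s/40} \ll s^{-4}$. By Cauchy's inequality
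$$
\sum_{\alpha \in \KK_X \text{ rough}} |w(\alpha) - 1| \ll \frac{X^n}{s\log X}.
$$
So we may insert the weight $w$ in (\ref{eRough}).

The fundamental lemma also provides a function $\nu \geq 1_{\text{rough}}$ of the form allowed in Proposition \ref{pLinear}, such that the sum of $\nu - 1_{\text{rough}}$ over $\fa \cap X\mathcal{B}$ is $O(se^{-s/10}X^n/\log X)$. Since $w \leq 1/\rho$, we may replace $1_{\text{rough}}$ by $\nu$. The resulting sum is $o(X^n/\log X)$ by Proposition \ref{pLinear}. This proves (\ref{eRough}) and hence Theorem \ref{tSpin}.
\end{proof}

\section{Proof of Theorem \ref{tMain} and its corollaries}
In Subsection \ref{ssPairing} we express the $16$-rank through a pairing $M_p$, and in Subsection \ref{ssFormula} we compute $M_p$ in terms of spins. In Subsection \ref{ssMain} we show that $M_p$ is equidistributed. Theorem \ref{tSpin} accounts for its symmetric part, and the Chebotarev Density Theorem for the rest.

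\subsection{Preparations}
\label{ssPairing}
For a prime $p \nmid 2d$ put $L_p := \Q(\sqrt{dp})$ and $\Cl_p := \Cl^+(dp)$. We view $\Cl_p^\vee := \mathrm{Hom}(\Cl_p, \Q/\Z)$ as the group of Galois characters of $L_p$ unramified at all finite places, and we identify $\FF_2$ with $\frac{1}{2}\Z/\Z$. Let $\chi_a$ be the character of $\Q(\sqrt{a})$.

We recall two facts from genus theory. First, the prime discriminants of $L_p$ other than $\pm p$ generate a subgroup of $\Q^*/\Q^{*2}$, which $a \mapsto \chi_a$ identifies with $\Cl_p^\vee[2]$. Let $A_p$ be the set of $a$ in this subgroup with $\chi_a \in 4\Cl_p^\vee$.

Second, let $V_p \subset \Q^*/\Q^{*2}$ be generated by the ramified primes $\ell \neq p$, together with $-1$ if $d > 0$. Define $c_p: V_p \to \Cl_p[2]$ by sending $\ell$ to the class of the prime above $\ell$, and $-1$ to the class of $(\sqrt{dp})$. Then $c_p$ is surjective with kernel of dimension $u$. Put $B_p := c_p^{-1}(4\Cl_p)$. Since $c_p(B_p) \subset 2\Cl_p$, every $b \in B_p$ is a norm from $L_p$. In particular $p$ splits in $\Q(\sqrt{b})$.

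If the $8$-rank is $r$, then $\dim A_p = r$ and $\dim B_p = r + u$. We have a well-defined bilinear pairing
$$
M_p: A_p \times B_p \to \FF_2, \qquad M_p(a, b) := \psi'(c_p(b)) \quad \text{for any } \psi' \text{ with } 4\psi' = \chi_a.
$$
Its left kernel consists of the $a$ with $\chi_a \in 8\Cl_p^\vee$, and so has dimension $\rk_{16}\Cl_p$. Following the approach of \cite{LW, Mil} in the cyclic case, we avoid characters of order $8$ by writing
\begin{equation}
\label{ePairing}
M_p(a, b) = \psi(\fc) \quad \text{whenever} \quad \psi \in 2\Cl_p^\vee, \quad 2\psi = \chi_a, \quad 2[\fc] = c_p(b).
\end{equation}
Note that $\psi \in 2\Cl_p^\vee$ if and only if $\psi \circ c_p = 0$.

Let $\psi \in \Cl_p^\vee$ have order $4$, with $2\psi = \chi_a$, and put $k := \Q(\sqrt{a})$. The field of $\psi$ is dihedral of degree $8$ over $\Q$ and cyclic over $L_p$. So it equals $k(\sqrt{\beta}, \sqrt{\bar{\beta}})$ for some $\beta \in k$ with $\beta\bar{\beta} \in adp \cdot \Q^{*2}$. We say that $\beta$ \emph{represents} $\psi$; then so does its conjugate $\bar{\beta}$. It follows that $p$ splits in $k$ and that $a$ is a norm from $\Q(\sqrt{-dp})$. Outside $\Sigma_0$, the element $\beta$ has odd valuation at exactly one prime, and this prime lies above $p$.

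We will use the following consequence of class field theory. Two primes $\fp, \fp_0$ outside $\Sigma$ of a number field $k$ have the same Frobenius in $k(\Sigma)/k$ if and only if there is $\eta \in k^*$ such that $(\eta)\fp\fp_0$ is the square of an ideal and $\eta$ is a square at all places above $\Sigma \cup \{\infty\}$.

\begin{proposition}
\label{pTransport}
Let $p, p_0 \nmid 2d$ be primes. \\
$(a)$ Let $\psi_0 \in \Cl_{p_0}^\vee$ have order $4$ and be represented by $\beta_0 \in k = \Q(\sqrt{a})$, with odd valuation at $\fp_0 \mid p_0$. Let $\fp$ be a prime of $k$ of norm $p$. Let $\eta \in k^*$ be a square at the places above $\Sigma_0 \cup \{\infty\}$, and suppose that $(\eta)\fp\fp_0$ is a square. Then $V_p = V_{p_0}$, and $\beta_0\eta$ represents a character $\psi \in \Cl_p^\vee$ with $2\psi = \chi_a$ and $\psi \circ c_p = \psi_0 \circ c_{p_0}$. \\
$(b)$ If $p$ and $p_0$ have the same Frobenius class in $\Omega_d$, then $A_p = A_{p_0}$ and $B_p = B_{p_0}$.
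\end{proposition}

\begin{proof}
Taking the norm of $\eta$ shows that $pp_0$ is a square at $\Sigma_0 \cup \{\infty\}$. Hence $V_p = V_{p_0}$. Put $\beta := \beta_0\eta$. The field $H := k(\sqrt{\beta}, \sqrt{\bar{\beta}})$ is cyclic of degree $4$ over $L_p$. At $\Sigma_0 \cup \{\infty\}$ it has the same completions as the field of $\psi_0$. Outside $\Sigma_0$ only $p$ ramifies in $H$, with ramification index $2$. So $H/L_p$ is unramified at all finite places. The values of $\psi \circ c_p$ at $\ell$ and at $-1$ lie in $\FF_2$, and they record whether $H/L_p$ splits completely above $\ell$ and $\infty$ respectively. This gives $(a)$.

In the situation of $(b)$, the definition of $\Omega_d$ provides $\fp$ and $\eta$ as in $(a)$ for every $\psi_0$ of order $4$. The same local comparison applies to the genus characters. By symmetry, the set of pairs $(2\psi, \psi \circ c_p)$ with $\psi \in \Cl_p^\vee[4]$ is the same for $p$ and for $p_0$. This set determines $A_p$. It also determines $B_p$, since $4\Cl_p$ is the common kernel of the characters in $\Cl_p^\vee[4]$.
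\end{proof}

The same set of pairs determines the $4$-rank, so we have also recovered Theorem \ref{tEight}. From now on we fix the class $\mathcal{C}$. We write $\PP$ for the set of primes with Frobenius class $\mathcal{C}$, and $A$, $B$ for the corresponding spaces.

\subsection{A formula for the pairing}
\label{ssFormula}
Let $K \subset \Q(\Sigma_0)$ be a field in which the primes of $\PP$ split completely, and put $G := \Gal(K/\Q)$. Fix $p_0 \in \PP$ and a prime $\fp_0$ of $K$ above it. Let $\fp$ be a prime of $K$ above $p \in \PP$. We call $\alpha \in K^*$ \emph{admissible} for $\fp$ if $(\alpha)\fp\fp_0$ is a square, $\alpha$ is a square at the places above $\Sigma_0$, and the norm of $\alpha$ to each quadratic subfield is totally positive. Such an $\alpha$ exists if $\fp$ and $\fp_0$ have the same Frobenius in $K(\Sigma_0)/K$.

We call $\alpha \in \OO_\Sigma$ \emph{separated} if $\alpha$ and $\sigma\alpha$ are coprime in $\OO_\Sigma$ for all $\sigma \neq 1$. When $[\alpha]_\sigma \neq 0$, we write $s_\sigma(\alpha) \in \FF_2$ for this sign in additive notation.

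\begin{proposition}
\label{pFormula}
Let $a \in A$ and $b \in B$ be non-trivial with $\sqrt{a}, \sqrt{b} \in K$. Let $S(a, b)$ be the set of $\sigma \in G$ on which both $\chi_a$ and $\chi_b$ are non-zero. For every sufficiently large finite set $\Sigma$ there are functions $\Phi_v: K \otimes \Q_v \to \frac{1}{4}\Z/\Z$, for $v \in \Sigma \cup \{\infty\}$, such that
\begin{equation}
\label{eFormula}
M_p(a, b) = \sum_{\sigma \in S(a, b)} s_\sigma(\alpha) + \sum_{v \in \Sigma \cup \{\infty\}} \Phi_v(\alpha)
\end{equation}
for all $p \in \PP - \Sigma$, all $\fp \mid p$ and all separated $\alpha$ admissible for $\fp$. The $\Phi_v$ are locally constant outside the zero set of a non-zero homogeneous polynomial, which vanishes at no such $\alpha$.
\end{proposition}

\begin{proof}
Let $\mathbb{A}$ be the affine space over $\Z[1/\Sigma]$ whose points are $\OO_\Sigma$. Over $\OO_\Sigma$ it has coordinates $X_\rho$ for $\rho \in G$, with $X_\rho(\alpha) = \rho\alpha$. Let $U \subset \mathbb{A}$ be the open subscheme on which at most one $X_\rho$ vanishes. Its $\Z[1/\Sigma]$-points are the separated elements.

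\medskip \noindent \emph{Step 1: the character and the ideal.} Choose $\psi_0 \in 2\Cl_{p_0}^\vee$ with $2\psi_0 = \chi_a$. Represent it by $\beta_0 \in \Q(\sqrt{a})$ with odd valuation at the prime below $\fp_0$, and write $\beta_0\bar{\beta}_0 = adp_0t^2$ with $t \in \Q^*$. Since $b$ is a norm from $L_{p_0}$, there is $\gamma_0 \in \Q(\sqrt{b})$ with $\gamma_0\bar{\gamma}_0 = -bdp_0$. We take $\Sigma$ so large that $\beta_0$, $\gamma_0$, $t$ and $2dp_0$ are units. Define the polynomials
$$
\mu := dp_0\prod_{\rho \in G} X_\rho, \qquad \beta := \beta_0\prod_{\chi_a(\rho) = 0} X_\rho, \qquad \gamma := \gamma_0\prod_{\chi_b(\rho) = 0} X_\rho = z + z'\sqrt{b},
$$
where $\mu$, $z$ and $z'$ are defined over $\Q$. Then $\beta\bar{\beta} = at^2\mu$ and $\gamma\bar{\gamma} = -b\mu$. The latter equation reads
\begin{equation}
\label{eConic}
z'^2 - \mu = z^2/b.
\end{equation}
On the scheme given by $w^2 = \mu$ with $\mu$ invertible, we obtain a $\Z/4$-torsor $\mathcal{T}$ by adjoining $\sqrt{a}$ and $\sqrt{\beta}$. The generator acts by $\sqrt{a} \mapsto -\sqrt{a}$ and $\sqrt{\beta} \mapsto tw\sqrt{a}/\sqrt{\beta}$. Replacing $w$ by $-w$ inverts this action.

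Let $\alpha$ be as in the proposition. It is divisible by $\fp$ and by no conjugate of $\fp$. Hence $z(\alpha)$ and all the $y_\sigma(\alpha)$ are non-zero. Choose $w \in L_p$ with $w^2 = \mu(\alpha)$. The fiber of $\mathcal{T}$ at $(\alpha, w)$ is a character $\psi$ of $L_p$. Proposition \ref{pTransport}$(a)$, with $\eta = N_{K/\Q(\sqrt{a})}(\alpha)$, shows that $\psi \in 2\Cl_p^\vee$ and $2\psi = \chi_a$.

Put $\xi := z'(\alpha) + w$, which has norm $z(\alpha)^2/b$. Choose a prime $\mathfrak{l}$ of $L_p$ above each split prime $\ell$, and put
$$
\fc := \prod_{\ell \text{ split}} \mathfrak{l}^{(v_\mathfrak{l}(\xi) - v_\mathfrak{l}(\bar{\xi}))/2}.
$$
The exponents are integers because $b$ is supported on ramified primes. Up to a rational factor, $(\xi)$ is $\fc^2$ times the ramified ideal of norm $|b|$. The norm of $\xi$ has the sign of $b$, so $2[\fc] = c_p(b)$. Therefore $M_p(a, b) = \psi(\fc)$ by (\ref{ePairing}).

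Let $Y \subset U$ be the divisor $z = 0$. On $Y$ we have $\gamma = -\bar{\gamma}$, so no $X_\rho$ vanishes there. By (\ref{eConic}) we may restrict $\mathcal{T}$ to $Y$ by setting $w = -z'$. Call the result $\tau \in H^1(Y, \frac{1}{4}\Z/\Z)$. A prime $\ell \notin \Sigma$ contributes to $\fc$ only if $\ell \mid z(\alpha)$. In that case $\ell$ splits. Choosing $\mathfrak{l}$ with $w \equiv -z'(\alpha) \bmod \mathfrak{l}$, we see that its exponent is $v_\ell(z(\alpha))$. Hence
\begin{equation}
\label{eSumY}
M_p(a, b) = \sum_{\ell \notin \Sigma, \ \ell \mid z(\alpha)} v_\ell(z(\alpha)) \cdot \tau(\alpha \bmod \ell) + \sum_{\ell \in \Sigma} \Phi_\ell'(\alpha),
\end{equation}
where a torsor over $\FF_\ell$ is identified with its value at Frobenius. Here $\Phi_\ell'(\alpha) = 0$ unless $\mu(\alpha) = w^2$ with $w \in \Q_\ell$, and then it is $\frac{1}{2}v_\ell((z' + w)/(z' - w))$ times the Frobenius of $\mathcal{T}$ at $(\alpha, w)$. This does not depend on the sign of $w$. Extended by zero where it is not defined, it is a locally constant function on the part of $K \otimes \Q_\ell$ where $z\mu \neq 0$.

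\medskip \noindent \emph{Step 2: residues in codimension $2$.} By homotopy invariance \cite[Proposition 8.6]{Rost}, the sequence of residue maps
\begin{equation}
\label{eGersten}
\mathrm{Br}(\Q(\mathbb{A}))[4] \to \bigoplus_{\mathrm{codim} \, D = 1} H^1(\Q(D), \Z/4) \to \bigoplus_{\mathrm{codim} \, Z = 2} H^0(\Q(Z), \mu_4^{\otimes -1})
\end{equation}
is exact, where $D$ and $Z$ run through the irreducible subvarieties of $\mathbb{A}_\Q$. For $\sigma \neq 1$ with fixed field $E$, let $Y_\sigma$ be the divisor $N_{E/\Q}(y_\sigma) = 0$. Its function field is that of the hyperplane $y_\sigma = 0$ over $E$, so $x_\sigma$ defines a quadratic character $\tau_\sigma$ of this field. We claim that
\begin{equation}
\label{eCycle}
(Y, \tau) + \sum_{\sigma \in S(a, b)} (Y_\sigma, \tau_\sigma)
\end{equation}
maps to zero in the last group of (\ref{eGersten}).

This may be checked over $\overline{\Q}$. There $\tau$ becomes the quadratic character of $\beta$, and the residue of the quadratic character of a function is its divisor modulo $2$. Write $Z_{\rho, \rho'}$ for the subspace $X_\rho = X_{\rho'} = 0$. On the hypersurface $\gamma + \bar{\gamma} = 0$, the divisor of $X_\rho$ is the sum of the $Z_{\rho, \rho'}$ with $\chi_b(\rho') \neq \chi_b(\rho)$. So $Z_{\rho, \rho'}$ has odd multiplicity in the divisor of $\beta$ exactly when $\chi_b(\rho) \neq \chi_b(\rho')$ and $\chi_a(\rho) \neq \chi_a(\rho')$, that is, when $\rho\rho' \in S(a, b)$. On the other hand, $Y_\sigma$ is the union of the hyperplanes $X_\rho = X_{\rho\sigma}$. On each of them $\tau_\sigma$ is the character of $X_\rho$, with residue $Z_{\rho, \rho\sigma}$. The two contributions cancel, which proves the claim.

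Hence there is a class $\mathcal{A}_{a, b} \in \mathrm{Br}(\Q(\mathbb{A}))[4]$ with residues (\ref{eCycle}). We normalize residues so that a cyclic algebra $(\chi, z)$ has residue $\chi$ along $z = 0$. We now use purity: on a regular integral scheme, a Brauer class of the function field that has invertible order and no residues in codimension $1$ extends to the whole scheme \cite[Section 3.7]{CTS}. So $\mathcal{A}_{a, b}$ is defined on the complement in $\mathbb{A}_\Q$ of the divisor $z = 0$ and of the $Y_\sigma$. For $\Sigma$ large it is defined on this complement over $\Z[1/\Sigma]$.

\medskip \noindent \emph{Step 3: reciprocity.} Let $\ell \notin \Sigma$, and let $\OO$ be the henselian local ring of $\mathbb{A}_{\Z_\ell}$ at the point $\alpha \bmod \ell$. If $\ell \mid z(\alpha)$, the restriction of $\tau$ to $\OO/(z)$ comes from the unramified character $\chi$ of $\Q_\ell$ with $\chi(\mathrm{Frob}) = \tau(\alpha \bmod \ell)$. Otherwise put $\chi := 0$. Consider
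$$
\mathcal{A}' := (\chi, z) + \sum_{\sigma \in S(a, b)} \ \sum_{\fq \mid \ell, \ \fq \mid y_\sigma(\alpha)} \mathrm{Cor}_{E_\fq/\Q_\ell}(x_\sigma, y_\sigma),
$$
where $\fq$ runs through primes of the fixed field $E$ of $\sigma$. In each term $x_\sigma$ is a unit, because $\alpha$ is separated. Thus $\mathcal{A}'$ and $\mathcal{A}_{a, b}$ have the same residues at all primes of $\OO$ of height $1$. By purity their difference lies in $\mathrm{Br}(\OO) = \mathrm{Br}(\FF_\ell) = 0$. Evaluating at $\alpha$, we find that $\inv_\ell \mathcal{A}_{a, b}(\alpha)$ is the term of (\ref{eSumY}) at $\ell$ plus the contribution of the primes above $\ell$ to $\sum_{\sigma \in S(a, b)} s_\sigma(\alpha)$.

The invariants of $\mathcal{A}_{a, b}(\alpha) \in \mathrm{Br}(\Q)$ sum to zero. This gives (\ref{eFormula}) with
$$
\Phi_\ell(\alpha) := \Phi_\ell'(\alpha) - \inv_\ell \mathcal{A}_{a, b}(\alpha), \qquad \Phi_\infty(\alpha) := -\inv_\infty \mathcal{A}_{a, b}(\alpha).
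$$
These functions are locally constant where $z\mu\prod_\sigma N_{E/\Q}(y_\sigma) \neq 0$.
\end{proof}

Since $S(a, b) = S(b, a)$, the spins cancel in $M_p(a, b) + M_p(b, a)$ for $a, b \in A \cap B$. We control this sum through the infinite place. An element of $A \cap B$ is a norm from both $\Q(\sqrt{dp})$ and $\Q(\sqrt{-dp})$, so it is positive.

\begin{proposition}
\label{pInfinity}
Suppose that $K \subset \R$. Let $a, b \in A \cap B$ be distinct and non-trivial, with $\sqrt{a}, \sqrt{b} \in K$. Let $\Psi$ be the sum of the functions $\Phi_\infty$ constructed for $(a, b)$ and for $(b, a)$. Let $H \subset G$ be a subgroup of order $4$. Let $\alpha$ and $\alpha'$ be two elements as in Proposition \ref{pFormula}, and suppose that $\rho\alpha$ and $\rho\alpha'$ have opposite signs exactly for $\rho \in H$. Then $\Psi(\alpha') - \Psi(\alpha)$ is $\frac{1}{2}$ if $(\chi_a, \chi_b)$ is injective on $H$, and $0$ otherwise.
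\end{proposition}

\begin{proof}
The class $\mathcal{A}_{a, b} + \mathcal{A}_{b, a}$ is ramified only along the two divisors $z = 0$. Join $\alpha$ to $\alpha'$ by a path in $\R^G$ in general position that changes the signs of the four coordinates $X_\rho$, $\rho \in H$, one at a time. It passes through five orthants $O_0, \dots, O_4$.

Consider the divisor $Y$ for the pair $(a, b)$. Near a real point $y$ of $Y$ our class is $(\tau(y), z)$ plus a constant, as in Step 3 above. So when the path crosses $Y$, the function $\Psi$ jumps by $\frac{1}{2}$ if $\beta < 0$ and does not jump if $\beta > 0$. On an orthant with $\mu < 0$ we have $\gamma\bar{\gamma} > 0$, so $z$ has the sign of $\gamma$ and there is no crossing. If $d > 0$, then $\beta > 0$ on $O_0$ and $O_4$, because the field of $\psi$ is totally real. Hence the outer orthants never contribute.

Now let an inner orthant with $\mu > 0$ be entered by changing the sign of $X_\rho$ and left by changing the sign of $X_{\rho'}$. The number of crossings inside it is odd if and only if $\gamma$ has opposite signs on the two neighbouring orthants. So this orthant contributes $\frac{1}{2}$ if and only if
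$$
\chi_b(\rho) \neq \chi_b(\rho') \quad \text{and} \quad \beta < 0.
$$
The inner orthants with $\mu > 0$ are $O_1$ and $O_3$ if $d < 0$, and $O_2$ if $d > 0$. The same rule holds for the pair $(b, a)$ with the roles exchanged.

If $(\chi_a, \chi_b)$ is not injective on $H$, order $H$ so that the first two elements have the same image, and likewise the last two. Then $O_1$ and $O_3$ fail the first condition, while for $d > 0$ the orthant $O_2$ fails the second. The total is $0$.

Otherwise order $H$ so that the images are $(0, 0), (0, 1), (1, 0), (1, 1)$. Let $d < 0$. For $(a, b)$ the first condition holds on $O_1$ and $O_3$, and $\beta$ has opposite signs on them. For $(b, a)$ the first condition fails on both. Now let $d > 0$. On $O_2$ the polynomial $\beta$ is positive for $(a, b)$, while both conditions hold for $(b, a)$. In either case the total is $\frac{1}{2}$.
\end{proof}

\subsection{Proof of Theorem \ref{tMain}}
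\label{ssMain}
We show that $M_p$ is equidistributed among all bilinear forms on $A \times B$ as $p$ runs through $\PP$. This implies the formula in the theorem. The last assertion then follows because $[\Omega_d : \Q]$ is a power of $2$. By orthogonality, we must show that every non-zero linear functional $\varphi$ on the space of bilinear forms satisfies
\begin{equation}
\label{eGoal}
\sum_{p \in \PP, \ p \leq x} (-1)^{\varphi(M_p)} = o\left(\frac{x}{\log x}\right).
\end{equation}

For quadratic $k$, the group $\Gal(k(\Sigma_0)/\Q)$ has an elementary abelian subgroup of index $2$, so its squares are central. Hence $\Gal(\Omega_d/\Q(\Sigma_0))$, which is generated by squares, is central in $\Gal(\Omega_d/\Q)$. In particular the latter group has nilpotency class at most $2$.

For $\sigma \in \Gal(\Q(\Sigma_0)/\Q)$ let $m_\sigma$ be the form $(a, b) \mapsto \chi_a(\sigma)\chi_b(\sigma)$, with the product taken in $\FF_2$. On $A + B$ these forms span all symmetric forms. So on $A \times B$ they span the forms whose restriction to $A \cap B$ is symmetric.

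\medskip \noindent \emph{Case 1: $\varphi(m_\sigma) \neq 0$ for some $\sigma$.} Fix $g \in \mathcal{C}$, and let $K$ be the subfield of $\Q(\Sigma_0)$ fixed by $g$. It contains the square roots of all elements of $A$ and $B$. The group $\Gal(\Omega_d/K)$ is generated by $g$ and a central subgroup, so it is abelian. Above each $p \in \PP$ lies the same number of primes $\fp$ of $K$ with Frobenius $g$. We may therefore sum over these $\fp$ in (\ref{eGoal}), and we may also fix their Frobenius in $K(\Sigma_0)/K$. Take one of them as $\fp_0$.

Write $\varphi$ as a sum of matrix entries and apply Proposition \ref{pFormula} to each, with $\Sigma$ so large that $\OO_\Sigma$ is a principal ideal domain. We get
$$
\varphi(M_p) = \sum_{\sigma \in S} s_\sigma(\alpha) + \Phi(\alpha), \qquad S := \{\sigma \in G : \varphi(m_\sigma) \neq 0\} \neq \emptyset.
$$
Here $\Phi$ is a function on $\prod_{v \in \Sigma \cup \{\infty\}} K \otimes \Q_v$. Outside a set of measure zero it is locally constant and invariant under positive scaling at infinity.

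Next fix the narrow ray class of $\fp$ modulo a high power $\mathfrak{f}$ of the product of the primes in $\Sigma$. The Frobenius conditions above are unions of such classes. Take a prime $\fp_1$ of degree $1$ in the class and an admissible $\alpha_1$ for it. After multiplying $\alpha_1$ by a square, we may assume that $\fa := \alpha_1\fp_1^{-1}$ is supported on $\Sigma$. For each $\fp$ of degree $1$ in the class, $\fa\fp$ has a generator $\alpha$ with $\alpha/\alpha_1 \equiv 1 \bmod \mathfrak{f}\infty$. This $\alpha$ is admissible for $\fp$ and separated. It is unique if we require it to lie in the usual fundamental cone for the units that are $1$ modulo $\mathfrak{f}\infty$.

The part of this cone of bounded norm is bounded, with boundary of measure zero. Primes of degree greater than $1$ are negligible. So the sum of $(-1)^{\varphi(M_p)}$ over the primes of norm at most $x$ in the ray class is a sum as in Theorem \ref{tSpin}, with $X = x^{1/[K : \Q]}$ and the involutions in $S$. This proves (\ref{eGoal}).

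\medskip \noindent \emph{Case 2: $\varphi(m_\sigma) = 0$ for all $\sigma$.} Let $a_1, \dots, a_t$ be a basis of $A \cap B$. Then
$$
\varphi(M) = \sum_{i < j} c_{ij}\big(M(a_i, a_j) + M(a_j, a_i)\big),
$$
and we may assume that $c_{12} = 1$. Now take $K := \Q(\sqrt{a_1}, \dots, \sqrt{a_t}) \subset \R$. Let $\sigma_1, \dots, \sigma_t$ be the dual basis of $G$, and put $H := \langle \sigma_1, \sigma_2 \rangle$. For $i < j$ the map $(\chi_{a_i}, \chi_{a_j})$ is injective on $H$ exactly when $(i, j) = (1, 2)$.

Choose a prime $\fp_0$ above $\PP$ for each element of $\Gal(K(\Sigma_0)/K)$ that is the Frobenius of such a prime. Take $\Sigma$ so large that $\OO_\Sigma$ is a principal ideal domain and that Proposition \ref{pFormula} applies to all these $\fp_0$ and all pairs $(a_i, a_j)$. Put $\Omega' := \Omega_d \cdot K(\Sigma)$. Let $\iota \in \Gal(\Omega'/\Q)$ be complex conjugation, lift $\sigma_1$ and $\sigma_2$ to $\Omega'$, and define the commutator
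$$
\kappa := [[\iota, \sigma_1], \sigma_2].
$$
It is trivial on $\Omega_d$, since $\Gal(\Omega_d/\Q)$ has class at most $2$. In $\Gal(K(\Sigma)/K)$ it is the product of the complex conjugations at the four real places indexed by $H$.

Let $h \in \Gal(\Omega'/\Q)$ lie above $\mathcal{C}$. Take any two primes of $\Omega'$ outside $\Sigma$ with Frobenius $h$ and $h\kappa$. Let $\fp \mid p$ and $\fp' \mid p'$ be the primes of $K$ below them, so that $p, p' \in \PP$. We claim that
\begin{equation}
\label{eFlip}
\varphi(M_{p'}) \neq \varphi(M_p).
\end{equation}
Use the prime $\fp_0$ with the same Frobenius as $\fp$ in $K(\Sigma_0)/K$, and choose $\alpha$ admissible for $\fp$ with $\alpha\OO_\Sigma = \fp\OO_\Sigma$. By class field theory there is $\eta \in K^*$ such that $(\eta)\fp\fp'$ is a square, $\eta$ is a square at the places above $\Sigma$, and $\rho\eta < 0$ exactly for $\rho \in H$. Above each real place of a quadratic subfield lies an even number of these four places. Hence $\alpha\eta$ is admissible for $\fp'$. After multiplying $\eta$ by a square we may assume that $\alpha\eta\OO_\Sigma = \fp'\OO_\Sigma$.

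By weak approximation and the existence of primes in ray classes, we can choose $\xi$ such that $\eta\xi^2$ is arbitrarily close to $1$ at the places above $\Sigma$, and $\xi\OO_\Sigma$ is a prime of degree $1$ not above $p'$. Then $\alpha' := \alpha\eta\xi^2$ is separated and admissible for $\fp'$, and $\Phi_\ell(\alpha') = \Phi_\ell(\alpha)$ for all $\ell \in \Sigma$ and all pairs $(a_i, a_j)$. The spins cancel in $\varphi$, so (\ref{eFormula}) and Proposition \ref{pInfinity} give (\ref{eFlip}).

Since the two primes were arbitrary, $\varphi(M_p)$ depends only on $h$. The bijection $h \mapsto h\kappa$ of the elements above $\mathcal{C}$ exchanges its two values. Now (\ref{eGoal}) follows from the Chebotarev Density Theorem for $\Omega'$. This completes the proof of Theorem \ref{tMain}. \qed

\begin{proof}[Proof of Corollary \ref{cSharp}]
By R\'edei \cite{Red} in the real case and Morton \cite{Mor} in the imaginary case, there are infinitely many quadratic fields of the given sign with ranks $r_2$, $r_4$ and $r_8$. Choose one with an odd ramified prime $p_0$ and write it as $\Q(\sqrt{dp_0})$. Apply Theorems \ref{tEight} and \ref{tMain} to the Frobenius class of $p_0$, and note that $P(r_8, r_8 + u, r_{16}) > 0$.
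\end{proof}

\begin{proof}[Proof of Corollary \ref{cPell}]
All densities here are relative to the primes $p \equiv 1 \bmod 4$. By the criteria of Dirichlet and Scholz \cite{Sch}, the primes for which $\Cl^+(qp)$ has $8$-rank $0$ and the equation is soluble have density $5/8$, while the primes with $8$-rank $1$ have density $1/8$. For the latter $A = \langle q \rangle$ and $B = \langle -1, q \rangle$. The equation is soluble if and only if $\ker c_p = \langle -1 \rangle$. If the functional $M_p(q, \cdot)$ on $B$ is non-zero, its kernel is $\ker c_p$. We have shown that each of the four functionals occurs with density $1/32$. One of them forces solubility and two exclude it, which gives the bounds $21/32$ and $22/32$.
\end{proof}

\end{document}
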